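# Quantum games with shared EPR pairs and the complexity of QMA(2) with limited entanglement

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies quantum Merlin–Arthur proof systems in which two provers share polynomially many EPR pairs and cannot communicate. We prove that these proof systems capture exactly NEXP, even with perfect completeness and inverse-polynomial soundness error. Aaronson, Beigi, Drucker, Fefferman, and Shor asked in 2009 whether such entanglement leaves the power of QMA(2) unchanged. It follows that it does so if and only if QMA(2) = NEXP. The main technical ingredient is a gain step that turns a successful cheating strategy into a state with contradictory entropies.

## 1 Introduction

A verifier cannot check that two quantum proofs are unentangled, and the class QMA(2) measures the value of being promised that they are. This paper determines what happens when the promise is relaxed to allow polynomially many shared EPR pairs.

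The study of QMA(2) began with Kobayashi, Matsumoto, and Yamakami [1]. Harrow and Montanaro [2] showed that two proofs are as good as polynomially many, and a quantum oracle separating QMA(2) from QMA was found recently [3]. Without oracles, the known bounds remain QMA ⊆ QMA(2) ⊆ NEXP.

Several stronger promises are known to yield NEXP. Jeronimo and Wu [4] proved this for unentangled proofs with nonnegative amplitudes. Bassirian, Fefferman, and Marwaha [5] showed that a single nonnegative proof gives NEXP for one constant gap, but only QMA for a larger gap. Internally separable proofs also give NEXP for a suitable constant gap [6].

#### Provers with limited entanglement

Aaronson, Beigi, Drucker, Fefferman, and Shor [7, §6.2] proposed a change in the opposite direction. In QMA(2; h), the provers share h EPR pairs, apply arbitrary local channels, and send the results to the verifier. They asked whether QMA(2; h) = QMA(2) for polynomial h.

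The closest work to ours is by Della Schiava and Mataraarachchi [8]. They proved that QMA(2; h) grows monotonically with h, and that it equals QMA(2) when h = O(log n). They left open whether polynomially many EPR pairs capture NEXP. They also asked whether QMA is unchanged when its witness is promised to be *flat*, meaning that its nonzero Schmidt coefficients are all equal.

#### The model as a quantum game

This model is a quantum game in the framework of Eisert, Wilkens, and Lewenstein [9], with channels as strategies. The referee distributes a maximally entangled state, asks no questions, and measures what is returned. Both players are paid the acceptance probability.

Bostanci and Watrous [10] proved that finding some approximate Nash equilibrium of an explicitly given quantum game is in PPAD. In the terms of such games, QMA(2; h) concerns the best equilibrium of a game given by a circuit.

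### Our results and contributions

We prove that polynomially many EPR pairs give exactly NEXP. This holds with perfect completeness and any inverse-polynomial soundness error, so it does not depend on a particular choice of gap. The same verifier shows that flat witnesses give NEXP. The first result settles the first question of [8] mentioned above. The second answers the other negatively unless QMA = NEXP.

We do not decide whether QMA(2) = NEXP. What we show is that the question of [7] is equivalent to that one.

One step of the method resembles a construction in [10]. There, a gain function applies the payoff operator, projects onto a cone, and normalizes. Exponentially large Lipschitz moduli do no harm in its analysis, because only their logarithms matter. We use a step of the same form, with the cone chosen from the cheating witness and the moduli measured in the spectral and trace norms. Their logarithms then bound changes in entanglement entropy. The PPAD theorem of [10] is not itself used.

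Three ideas are borrowed:

- Encoding an assignment as a superposition of vertex–label pairs goes back to Blier and Tapp [11], and is central to [4, 5].
- The obstruction to preparing states with widely spread Schmidt coefficients from EPR pairs is due to Hayden and Winter [12] and Harrow and Lo [13].
- Trading the degree of an energy filter against the entanglement it creates is the method behind the area laws in [14, 15].

## 2 Technical preliminaries

We assume familiarity with basic quantum information theory [16]. Throughout, $\Sigma=\{0,1\}^4$ is the set of *labels*, and constants hidden by $O(\cdot)$ are absolute.

### 2.1 Flat states

We identify a bipartite vector with its matrix of coefficients, and write $\|\cdot\|_1$ and $\|\cdot\|_\infty$ for the trace and spectral norms. The Euclidean norm of a vector is written $\|\cdot\|$.

A unit vector $\Omega$ is *$D$-flat* if it has $D$ nonzero Schmidt coefficients, all equal. In this case

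$$\|\Omega\|_\infty=D^{-1/2}\qquad\text{and}\qquad\|\Omega\|_1=D^{1/2}.$$

Let $\{P_y\}$ and $\{P'_y\}$ each be a family of mutually orthogonal projections. The *pinching* $M\mapsto\sum_yP_yMP'_y$ increases neither norm. Indeed, it is the average of $(\sum_y\epsilon_yP_y)M(\sum_y\epsilon_yP'_y)$ over random signs $\epsilon_y$.

### 2.2 Entropy

We write $S$ for both Shannon and von Neumann entropy, with natural logarithms. For a square matrix $G$, let $\operatorname{off}(G)=G-\operatorname{diag}(G)$. The following facts are standard.

**(E1)** The entanglement entropy of a bipartite unit vector $M$ lies between $-2\ln\|M\|_\infty$ and $2\ln\|M\|_1$.

**(E2)** Conditional entropy obeys the chain rule and does not increase under further conditioning. If $X$ is classical, then $S(X|E)\ge0$ and $S(XE)\ge S(X)$.

**(E3)** Let vectors $x_a$ have a Gram matrix $G$ of trace one. In the state $\sum_a|a\rangle\langle a|\otimes x_ax_a^*$ on registers $W,E$,

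$$S(W|E)=S(\operatorname{diag}G)-S(G)\ge\tfrac12\|\operatorname{off}(G)\|_1^2 .$$

The middle expression is the relative entropy of $G$ with respect to its diagonal, so the bound is Pinsker's inequality.

**(E4)** Two distributions on at most $d\geq2$ points, at total variation distance $s$, have entropies differing by $O(\sqrt s\,\ln d)$.

### 2.3 NEXP and agreement instances

We use the following consequence of the main theorem of Ben-Sasson and Viola [17].

**Theorem 1.** *For every language in NEXP there is a polynomial-time algorithm that, on input $x$, outputs maps $q_1,\dots,q_s:\{0,1\}^r\to\{0,1\}^r$ and a 3CNF formula $F$ in $s$ variables, with these properties.*

1. *Each output bit of each $q_i$ is an input bit, a negated input bit, or a constant.*
2. *If $x$ is in the language, some $\pi:\{0,1\}^r\to\{0,1\}$ satisfies $F(\pi(q_1(w)),\dots,\pi(q_s(w)))=1$ for all $w$.*
3. *If $x$ is not in the language, every $\pi$ satisfies this for at most half of the strings $w$.*

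An *agreement instance* has a set $\mathcal U$ of *positions*, whose size is a power of two. For each *seed* $z$, which is a bit string of fixed length, it specifies a permutation $\sigma_z$ of $\mathcal U$ and two functions $f_z,f'_z:\mathcal U\times\Sigma\to\{\pm1\}$. Its *value* is the maximum, over labelings $\lambda:\mathcal U\to\Sigma$, of

$$\Pr_{z,u}\bigl[f_z(u,\lambda(u))=f'_z(\sigma_zu,\lambda(\sigma_zu))\bigr].$$

**Lemma 2.** *A 3CNF formula with $2^\rho$ clauses determines an agreement instance with $2^{\rho+2}$ positions and seeds of length $O(\rho)$. The value is 1 if the formula is satisfiable. It is at most $1-\Omega(\delta_0)$ if every assignment violates a $\delta_0$ fraction of the clauses.*

*Consequently, every language in NEXP reduces to distinguishing value 1 from value at most $1-1/\mathrm{poly}(n)$, for instances in which $\sigma_z,\sigma_z^{-1},f_z,f'_z$ are computable in polynomial time and $|\mathcal U|$ depends only on the input length $n$.*

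*Proof.* Give each clause four slots by repeating literals. A position is a clause together with a slot. A label proposes values for the variables in the four slots of that clause. The seed selects one of the following checks, with probabilities $1/4,1/4,1/2$.

1. The permutation is the identity, $f'=1$, and $f(u,a)=1$ exactly when $a$ satisfies the clause of $u$.
2. The permutation cyclically shifts the slot by a random amount. The functions compare one randomly chosen bit of the two labels.
3. For each variable, the permutation cyclically shifts the list of positions it occupies, by a random integer in $[0,|\mathcal U|)$. The functions compare the bits that the two labels assign to their own slots.

A satisfying assignment gives value 1.

Conversely, suppose a labeling fails with probability $e$. Assign each variable the majority of the bits proposed at its positions. In the third check, each shift of a list of length $d$ has probability at least $1/(2d)$. Hence all but an $O(e)$ fraction of positions agree with the majority. By the first two checks, all but an $O(e)$ fraction of clauses carry four identical satisfying labels. The assignment therefore violates an $O(e)$ fraction of the clauses.

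For the last claim, apply this construction to the formula that has one clause for each string $w$ and each clause of $F$ in Theorem 1. By adding unused random bits and repeating clauses, we may assume that $r$ depends only on $n$, and that the number of clauses of $F$ is a power of two $C$ depending only on $n$. Then $\delta_0=1/(2C)$.

For each clause of $F$ and each slot, the strings $w$ that address a given variable form a subcube or the empty set. The lists in the third check can therefore be counted and indexed in polynomial time. ∎

## 3 Definitions of the proof systems

A verifier is a polynomial-time quantum algorithm. It receives an input $x$ of length $n$ and two polynomial-size registers $\mathsf A$ and $\mathsf B$.

Let $h$ be a polynomially bounded, efficiently computable function. An *$h$-witness* is a state of $(\mathsf A,\mathsf B)$ obtained by applying local channels to $h(n)$ EPR pairs. By Stinespring's theorem, it is the marginal of a $2^{h(n)}$-flat vector across $\mathsf{AE}_A:\mathsf{BE}_B$, for some finite-dimensional environments $\mathsf E_A$ and $\mathsf E_B$.

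Following [8], a problem is in QMA(2; h) if some verifier has maximum acceptance probability, over $h$-witnesses, at least $b$ on yes-instances and at most $a$ on no-instances, where $b-a\ge1/\mathrm{poly}(n)$. The class $\mathrm{QMA}^{\mathrm{flat}}$ is defined in the same way. Its maximum is over pure states that are flat across $\mathsf A:\mathsf B$, of any Schmidt rank.

**Theorem 3.** *For every language in NEXP and every polynomial $p\geq 1$, there are a polynomially bounded function $h$ and a verifier with these properties.*

1. *On yes-instances, some pure flat $h$-witness is accepted with probability 1.*
2. *On no-instances, every $h$-witness and every pure flat witness is accepted with probability at most $1/p(n)$.*

**Corollary 4.** *Taking the union over polynomially bounded $h$,*

$$\bigcup_h\mathrm{QMA}(2;h)=\mathrm{QMA}^{\mathrm{flat}}=\mathrm{NEXP}.$$

*Moreover, if $h(n)\ge n^c$ for a constant $c>0$, then QMA(2; h) = QMA(2) if and only if QMA(2) = NEXP.*

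**Corollary 5.** *Consider explicitly given two-player games in which the referee distributes a maximally entangled state, the players apply channels, and a measurement determines a common payoff in $\{0,1\}$. For every constant $\varepsilon>0$, it is NP-hard under quasipolynomial-time reductions to distinguish the following cases: some Nash equilibrium has expected payoff 1, or every pair of strategies has expected payoff at most $\varepsilon$.*

## 4 NEXP from shared EPR pairs

This section proves the results just stated. We begin with an overview.

The honest witness encodes a labeling on many coordinates, and is a uniform superposition over $m$ *sectors*. The first prover holds vertices and their labels. The second holds the same vertices and copies of some of the labels, with more labels copied in higher sectors. An honest label is a function of its vertex, so copying it does not change the Schmidt coefficients. The whole witness is therefore flat.

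On a no-instance, any state that passes the verifier's consistency tests must have uncertain labels. Copying such labels increases the entanglement, unless the labels are already recorded in the provers' environments. The first possibility conflicts with flatness, provided that two sectors are coherent with each other. The second needs more entanglement than the provers have. So the sectors are nearly incoherent, and the verifier's test for their uniform superposition succeeds with probability about $1/m$.

### 4.1 The verifier

Fix an agreement instance, a number $\delta\in(0,1]$, and a power of two $m\ge2$. A *vertex* is a triple $v=(b,\xi,u)$, with a *side* $b\in\{0,1\}$, a *color* $\xi\in\{0,\dots,m-1\}$, and a position $u\in\mathcal U$. There are $N=2m|\mathcal U|$ vertices. Let $\mathcal K$ be the space with basis $|v,a\rangle$, for vertices $v$ and labels $a$.

#### Tests

A *test* $z$ consists of a perfect matching $\tau_z$ between the two sides, together with signs $s_z(v,a)\in\{\pm1\}$. We identify the colors and the positions with cyclic groups, and choose a test as follows.

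- *Color test* (probability 1/4). Choose a color $r$ and a string $y\in\Sigma$ uniformly. Match $(0,\xi,u)$ with $(1,\xi+r,u)$, and use the signs $(-1)^{a\cdot y}$.
- *Amplitude test* (probability 1/4). Choose $r\in\mathcal U$ uniformly. Match $(0,\xi,u)$ with $(1,\xi,u+r)$, and use the sign 1.
- *Instance test* (probability 1/2). Choose a seed $z$ of the instance. Match $(0,\xi,u)$ with $(1,\xi,\sigma_zu)$, using the signs $f_z$ on side 0 and $f'_z$ on side 1.

Let $\Pi_z$ be the projection onto the span of the orthonormal vectors

$$\frac1{\sqrt{32}}\sum_{a\in\Sigma}\Bigl(s_z(v,a)|v,a\rangle-s_z(\tau_zv,a)|\tau_zv,a\rangle\Bigr),\qquad v\text{ on side }0,$$

and let $L=\mathbb E_z\Pi_z$. On $\mathcal K^{\otimes k}$, with $L_j$ acting on coordinate $j$, define

$$\bar L=\frac1k\sum_{j=1}^kL_j\qquad\text{and}\qquad Q=(I-\bar L)^t .$$

Both operators lie between $0$ and $I$. The integers $k$ and $t$ are chosen below.

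#### Sectors

For $i\in\{0,\dots,m-1\}$, let $\mu_i(v,a)=a$ if the color of $v$ is less than $i$, and let $\mu_i(v,a)=0000$ otherwise. We apply $\mu_i$ coordinatewise to $k$-tuples, and define the isometry

$$J_i|\mathbf v,\mathbf a\rangle=|\mathbf v,\mathbf a\rangle\otimes|\mathbf v,\mu_i(\mathbf v,\mathbf a)\rangle .$$

Each witness register has the space $\mathbb C^m\otimes\mathcal K^{\otimes k}$. The provers share $h=\log_2(mN^k)$ EPR pairs.

#### The procedure

1. When $\mathsf A$ contains $(i,\mathbf v,\mathbf a)$, reversibly XOR $(i,\mathbf v,\mu_i(\mathbf v,\mathbf a))$ into $\mathsf B$. Reject unless $\mathsf B$ is then zero.
2. Reject unless the sector register of $\mathsf A$ is found in the uniform superposition.
3. Repeat the following $t$ times. Prepare a uniform superposition over coordinates $j$ and the random bits that specify a test $z$. Controlled on these, measure $\Pi_z$ on coordinate $j$, and reject if the state lies in its range. Then reject unless the control register is found in the uniform superposition.
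4. Accept.

Each successful round of step 3 applies the operator $I-\bar L$.

To measure $\Pi_z$, first relabel side 1 so that matched vertices differ only in their side. Apply the signs, with an extra minus sign on side 1, and apply Hadamard gates to the side and label qubits. Check whether these five qubits are zero, and then undo the change of basis. For the instances in the last part of Lemma 2, all of this can be done exactly, in polynomial time, with Hadamard gates and reversible classical gates.

Let $\Omega$ be a purification of the witness, and define

$$X_i=J_i^*\bigl(\langle i|\otimes\langle i|\bigr)\Omega\ \in\ \mathcal K^{\otimes k}\otimes\mathcal E_A\otimes\mathcal E_B .$$

Then $\sum_i\|X_i\|^2\le1$, and

$$\Pr[\text{accept}]=\frac1m\Bigl\|\sum_iQX_i\Bigr\|^2\le\frac1m+(m-1)\max_{i<i'}\bigl|\langle QX_i,QX_{i'}\rangle\bigr| .\tag{1}$$

#### Completeness

Suppose that $\lambda$ is a labeling of value 1. Give each vertex the label of its position. The provers regard their EPR pairs as a shared uniform superposition over $(i,\mathbf v)$. The first appends $\lambda(\mathbf v)$ and the second appends $\mu_i(\mathbf v,\lambda(\mathbf v))$. The resulting witness is pure and flat.

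For this witness, $X_i=m^{-1/2}c^{\otimes k}$, where $c=N^{-1/2}\sum_v|v,\lambda(v)\rangle$. In every test, the signs at the chosen labels of two matched vertices agree. Hence $Lc=0$, and the verifier accepts with probability 1.

#### Parameters

Let $\theta_0\in(0,1)$ be a small absolute constant, to be fixed in Lemma 8. Set

$$\ell=\ln(17N),\qquad\alpha=\frac\delta{8m},\qquad\theta=\frac{\theta_0}{m^2}\Bigl(\frac\delta{m\ell}\Bigr)^4,\qquad\gamma=\frac1{4m^4}.$$

Choose an integer $t$, and then a power of two $k$, such that

$$t\ge\frac{8\ell\ln(1/\gamma)}{\theta\alpha},\qquad k\ge\frac{16\ell(\beta+\ln m)}{\theta\alpha},\qquad\text{where }\beta=8t\ln17+5\ln(1/\gamma).\tag{2}$$

Both can be taken polynomial in $m$, $1/\delta$, and $\log|\mathcal U|$.

### 4.2 Bounds on Lipschitz moduli

For $g\in\mathcal K^{\otimes k}\otimes\mathcal E_A\otimes\mathcal E_B$, regard $J_ig$ as a matrix. Its rows are indexed by the first copy of $\mathcal K^{\otimes k}$ together with $\mathcal E_A$. Its columns are indexed by the second copy together with $\mathcal E_B$. For $p\in\{1,\infty\}$, define the norm

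$$\|g\|_{i,p}=\|J_ig\|_p .$$

**Lemma 6.** *The following statements hold for every sector $i$.*

1. *If $\Omega$ is $D$-flat, then $\|X_i\|_{i,\infty}\le D^{-1/2}$ and $\|X_i\|_{i,1}\le D^{1/2}$.*
2. *The map $I-\bar L$ is 17-Lipschitz with respect to both $\|\cdot\|_{i,1}$ and $\|\cdot\|_{i,\infty}$.*
3. *Let $i\le i'$. Let $R$ be a projection on $\mathcal K^{\otimes k}\otimes\mathcal E_A$ that is block diagonal with respect to the value of $(\mathbf v,\mu_{i'}(\mathbf v,\mathbf a))$. Then*
$$\|Rg\|_{i,\infty}\le\|g\|_{i,\infty}\qquad\text{and}\qquad\|Rg\|_{i',1}\le\sqrt{\operatorname{rank}R}\;\|g\|.$$

*Proof.* The matrix $J_iX_i$ is obtained from a submatrix of $\Omega$ by a pinching, whose blocks are indexed by the value of $(\mathbf v,\mu_i(\mathbf v,\mathbf a))$. This proves the first statement.

For the second, $\Pi_z$ is $1/32$ times a sum of $2\cdot16^2$ operators of the form

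$$T=\sum_v\pm|\tau v,a'\rangle\langle v,a| .$$

Here $a$ and $a'$ are fixed labels, and $\tau$ is either the identity or the involution $\tau_z$. Define

$$T'=\sum_v|\tau v,\mu_i(\tau v,a')\rangle\langle v,\mu_i(v,a)| .$$

Both $T$ and $T'$ are contractions. On the coordinate where they act, $J_iT=(T\otimes T')J_i$. Thus $T$ increases neither norm, and $\Pi_z$ is 16-Lipschitz. Averaging over coordinates and tests proves the second statement.

For the third, the value of $(\mathbf v,\mu_{i'}(\mathbf v,\mathbf a))$ determines that of $(\mathbf v,\mu_i(\mathbf v,\mathbf a))$. It follows that $J_iRg$ and $J_{i'}Rg$ are obtained by multiplying the matrices $J_ig$ and $J_{i'}g$ on the left by $R$. This does not increase the spectral norm. The matrix $J_{i'}Rg$ has rank at most $\operatorname{rank}R$ and Frobenius norm at most $\|g\|$, which bounds its trace norm. ∎

### 4.3 A gain step

Suppose that one of the inner products in (1) is not small. This gives a weak correlation between two vectors, one with small spectral norm and the other with small trace norm. The next lemma produces a single vector that has both properties and nearly passes the tests.

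**Lemma 7.** *Let $\Omega$ be $D$-flat, for any $D$. Suppose that $i<i'$ and $|\langle QX_i,QX_{i'}\rangle|\ge m^{-2}$. Then there is a unit vector $g$ such that*

$$\langle g,\bar Lg\rangle\le\frac{\ln(1/\gamma)}t,\qquad\|g\|_{i,\infty}\le\frac{17^{3t}}{\gamma\sqrt D},\qquad\|g\|_{i',1}\le\frac{17^t\sqrt D}{\gamma^{3/2}} .$$

*Proof.* Write $X=X_i$ and $Y=X_{i'}$. Let $R$ project onto the left singular vectors of the matrix $J_{i'}Y$ whose singular values are at least $\gamma D^{-1/2}$. This matrix is block diagonal with respect to $(\mathbf v,\mu_{i'}(\mathbf v,\mathbf a))$, and so $R$ is as well. The bound $\|Y\|_{i',1}\le\sqrt D$ gives

$$\operatorname{rank}R\le D/\gamma\qquad\text{and}\qquad\|Y-RY\|^2\le\gamma .$$

The gain step applies $Q^2$, projects onto the range of $R$, applies $Q$, and normalizes:

$$w=RQ^2X,\qquad g=\frac{Qw}{\|Qw\|}.$$

We first bound the denominator. Since $m^{-2}=2\sqrt\gamma$,

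$$\|w\|\ge|\langle Q^2X,RY\rangle|\ge|\langle Q^2X,Y\rangle|-\sqrt\gamma\ge\sqrt\gamma .$$

Therefore

$$\|Qw\|\ge|\langle QX,Qw\rangle|=\|w\|^2\ge\gamma .$$

By Lemma 6, and because $\|Q^2X\|\le1$,

$$\|Qw\|_{i,\infty}\le17^{3t}D^{-1/2}\qquad\text{and}\qquad\|Qw\|_{i',1}\le17^t(D/\gamma)^{1/2}.$$

Dividing by $\|Qw\|$ gives the two norm bounds.

Finally, let $M_s=\langle w,(I-\bar L)^sw\rangle$. The ratios $M_{s+1}/M_s$ are nondecreasing by the Cauchy–Schwarz inequality. As $M_0\le1$ and $M_{2t}\ge\gamma^2$, we have $M_{2t+1}/M_{2t}\ge\gamma^{1/t}$. Hence

$$\langle g,\bar Lg\rangle=1-\frac{M_{2t+1}}{M_{2t}}\le1-\gamma^{1/t}\le\frac{\ln(1/\gamma)}t .\qquad∎$$

### 4.4 The entropy of a single coordinate

Fix a color $i$ and a finite-dimensional Hilbert space $\mathcal H$. Consider a unit vector

$$c=\sum_{v,a}|v,a\rangle\otimes c(v,a)\in\mathcal K\otimes\mathcal H .$$

Let $G_v$ be the Gram matrix of the vectors $(c(v,a))_{a\in\Sigma}$, and define

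$$\kappa(c)=\sum_{v\text{ of color }i}\|\operatorname{off}(G_v)\|_1 .$$

This measures the failure of different labels to be orthogonal at color $i$.

Let $(V,W)$ take the value $(v,a)$ with probability $\|c(v,a)\|^2$. Let $C=W$ if $V$ has color $i$, and let $C$ be a blank symbol otherwise.

**Lemma 8.** *The following holds if $\theta_0$ is sufficiently small. Suppose the instance has value at most $1-\delta$, and that $\langle c,Lc\rangle\le\theta$ and $\kappa(c)^2\le\theta$. Then*

$$S(C|V)\ge\alpha\qquad\text{and}\qquad S(VC)\ge\ln N+\alpha .$$

*Proof.* Put $\zeta=m\sqrt\theta$ and $x=\sqrt N\,c$, so that $\mathbb E_v\sum_a\|x(v,a)\|^2=1$. For a sign function $f$ on $\Sigma$, write $x_f(v)=\sum_af(a)x(v,a)$. By the definition of $\Pi_z$,

$$\langle c,Lc\rangle=\frac1{64}\,\mathbb E_{z,v}\bigl\|x_{s_z(v,\cdot)}(v)-x_{s_z(\tau_zv,\cdot)}(\tau_zv)\bigr\|^2 .\tag{3}$$

Each of the three kinds of test therefore contributes $O(\theta)$.

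*Removing the side and the color.* The color test and Parseval's identity give

$$\mathbb E_{\xi,\xi',u}\sum_a\bigl\|x((0,\xi,u),a)-x((1,\xi',u),a)\bigr\|^2=O(\theta),$$

where the colors $\xi$ and $\xi'$ are independent. Let $\bar x(u,a)$ be the average of $x((b,\xi,u),a)$ over $b$ and $\xi$. Writing $u$ for the position of $v$, we obtain

$$\mathbb E_v\sum_a\|x(v,a)-\bar x(u,a)\|^2=O(\theta).$$

Since $L\le I$, the right side of (3) remains $O(\theta)$ when $x$ is replaced by $\bar x$.

Let $\bar G_u$ be the Gram matrix of $(\bar x(u,a))_a$. The Cauchy–Schwarz inequality gives

$$\mathbb E_v\|NG_v-\bar G_u\|_1=O(\sqrt\theta).\tag{4}$$

A $1/m$ fraction of the vertices have color $i$, and $\bar G_u$ does not depend on the color. Combining (4) with $\kappa(c)\le\sqrt\theta$ therefore gives

$$\mathbb E_u\|\operatorname{off}(\bar G_u)\|_1=O(\zeta).\tag{5}$$

*Obtaining distributions on labels.* Let $q(u,a)=\|\bar x(u,a)\|^2$ and $\phi=\mathbb E_u\bar x_1(u)$, where the subscript 1 denotes the constant sign function. Then $\|\phi\|\le4$, and the amplitude test gives $\mathbb E_u\|\bar x_1(u)-\phi\|^2=O(\theta)$.

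For every sign function $f$,

$$\Bigl|\langle\bar x_1(u),\bar x_f(u)\rangle-\sum_af(a)q(u,a)\Bigr|\le16\,\|\operatorname{off}(\bar G_u)\|_1 .$$

Together with (5), this shows that for any choice of sign functions $f_u$,

$$\mathbb E_u\Bigl|\langle\phi,\bar x_{f_u}(u)\rangle-\sum_af_u(a)q(u,a)\Bigr|=O(\zeta).\tag{6}$$

Taking $f_u=1$ shows that $\sum_aq(u,a)$ is within $O(\zeta)$ of the constant $\|\phi\|^2$, on average over $u$. Its mean is $1-O(\theta)$, so it is also within $O(\zeta)$ of 1 on average.

Normalize $q(u,\cdot)$ to a probability distribution $r(u,\cdot)$, chosen arbitrarily if $q(u,\cdot)=0$. Then

$$\mathbb E_u\sum_a|q(u,a)-r(u,a)|=O(\zeta).\tag{7}$$

*Using the soundness of the instance.* Take inner products with $\phi$ in the instance test, and apply (6) and (7). Since each $\sigma_z$ preserves the uniform distribution,

$$\mathbb E_{z,u}\Bigl|\sum_af_z(u,a)\,r(u,a)-\sum_af'_z(\sigma_zu,a)\,r(\sigma_zu,a)\Bigr|=O(\zeta).$$

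Let $\lambda(u)$ be a most likely label under $r(u,\cdot)$, and let $\nu=\mathbb E_u[1-r(u,\lambda(u))]$. Replacing each of the two sums by its sign at the most likely label changes the expectation by at most $4\nu$ in total. The labeling $\lambda$ fails with probability at least $\delta$, so

$$2\delta\le4\nu+O(\zeta).$$

For small $\theta_0$, it follows that $\nu\ge\delta/4$.

*Bounding the entropies.* Consider the distribution that gives $(v,a)$ probability $r(u,a)/N$. Under it, $S(V)=\ln N$ and

$$S(C|V)=\frac1m\,\mathbb E_u\,S(r(u,\cdot))\ge\frac\nu m\ge2\alpha .$$

Here we used that the entropy of a distribution is at least one minus its largest probability.

By (4) and (7), the actual distribution of $(V,W)$ is within total variation distance $O(\zeta)$ of this one. By (E4), the entropies $S(V)$ and $S(VC)$ change by

$$O(\sqrt\zeta\,\ell)=O(\theta_0^{1/4}\delta/m).$$

For small $\theta_0$ this is at most $\alpha/2$, which proves both inequalities. ∎

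### 4.5 Soundness

**Lemma 9.** *Suppose the instance has value at most $1-\delta$. Then every $h$-witness and every pure flat witness is accepted with probability at most $2/m$.*

*Proof.* The witness has a $D$-flat purification $\Omega$. For an $h$-witness, $D=mN^k$. For a pure flat witness, $D$ is arbitrary and the environments are trivial.

By (1), it suffices to show that $|\langle QX_i,QX_{i'}\rangle|<m^{-2}$ whenever $i<i'$. Suppose this fails for some pair, and let $g$ be the vector given by Lemma 7.

Measure all $k$ coordinates of $g$ in the standard basis, obtaining vertices $\mathbf V$ and labels $\mathbf W$. All entropies below refer to the resulting classical-quantum state, which includes both environments. Define

$$\mathbf Z=\mu_i(\mathbf V,\mathbf W)\qquad\text{and}\qquad\mathbf Z'=\mu_{i'}(\mathbf V,\mathbf W).$$

Let $C_j=W_j$ if $V_j$ has color $i$, and let $C_j$ be blank otherwise. Both $\mathbf Z$ and $\mathbf C$ are functions of $(\mathbf V,\mathbf Z')$.

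*Entropy bounds from the gain step.* The second party's marginal of $J_ig$ is the state of $(\mathbf V,\mathbf Z,\mathsf E_B)$. Likewise, that of $J_{i'}g$ is the state of $(\mathbf V,\mathbf Z',\mathsf E_B)$. Lemma 7 and (E1) give

$$\begin{aligned}
S(\mathbf V\mathbf Z\mathsf E_B)&\ge\ln D-6t\ln17-2\ln(1/\gamma),\\
S(\mathbf V\mathbf Z'\mathsf E_B)&\le\ln D+2t\ln17+3\ln(1/\gamma).
\end{aligned}$$

By (E2), it follows that

$$S(\mathbf V\mathbf C)\le\ln D+\beta\qquad\text{and}\qquad S(\mathbf C\,|\,\mathbf V\mathbf Z\mathsf E_B)\le\beta .\tag{8}$$

*Passing to one coordinate.* Let $Y_j$ denote the vertices and labels in all coordinates other than $j$. Conditioning $g$ on $Y_j=y$ gives a unit vector $c_{j,y}\in\mathcal K\otimes\mathcal E_A\otimes\mathcal E_B$. Choose $j$ uniformly, and choose $y$ according to the distribution of $Y_j$. Then

$$\mathbb E_{j,y}\langle c_{j,y},Lc_{j,y}\rangle=\langle g,\bar Lg\rangle\le\frac{\ln(1/\gamma)}t .\tag{9}$$

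Apply the chain rule to the second inequality in (8), and condition each term further. This gives

$$\sum_{j=1}^kS(C_j\,|\,V_jZ_jY_j\mathsf E_A\mathsf E_B)\le\beta .$$

Once $V_j$ is fixed, at least one of $C_j$ and $Z_j$ is constant. We may therefore omit $Z_j$:

$$\sum_{j=1}^kS(C_j\,|\,V_jY_j\mathsf E_A\mathsf E_B)\le\beta .\tag{10}$$

Given all vertices and labels, the joint state of the two environments is pure. So (E3) applies for each value of $Y_j$ and each value of $V_j$ of color $i$. With the Cauchy–Schwarz inequality, (10) yields

$$\mathbb E_{j,y}\,\kappa(c_{j,y})^2\le\frac{2\beta}k .\tag{11}$$

Let $\varrho$ be the probability that $c_{j,y}$ violates one of the two hypotheses placed on $c$ in Lemma 8. By (9), (11), Markov's inequality, and (2),

$$\varrho\le\frac1\theta\Bigl(\frac{\ln(1/\gamma)}t+\frac{2\beta}k\Bigr)\le\frac\alpha{4\ell}.$$

Note also that $(\beta+\ln m)/k\le\alpha/16$, by (2).

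*The case of an $h$-witness.* The chain rule and Lemma 8 give

$$S(\mathbf V\mathbf C)\ge\sum_jS(V_jC_j\,|\,Y_j)\ge k(1-\varrho)(\ln N+\alpha)\ge k\ln N+\frac{3k\alpha}4,$$

where we used $\ln N+\alpha\le\ell$. On the other hand, $D=mN^k$, so (8) gives

$$S(\mathbf V\mathbf C)\le k\ln N+\ln m+\beta\le k\ln N+\frac{k\alpha}{16}.$$

These bounds contradict each other.

*The case of a pure flat witness.* The environments are trivial, so (10) and Lemma 8 give

$$\frac\beta k\ge\frac1k\sum_jS(C_j\,|\,V_jY_j)\ge(1-\varrho)\alpha\ge\frac\alpha2 .$$

This contradicts $\beta/k\le\alpha/16$. ∎

### 4.6 Completing the proofs

*Proof of Theorem 3.* Use the agreement instances of Lemma 2, with $\delta=1/\mathrm{poly}(n)$. Let $m$ be the least power of two that is at least $2p(n)$. Then $k$, $t$, and $h$ are polynomially bounded functions of $n$, and the verifier runs in polynomial time. Completeness was shown in Section 4.1, and soundness is Lemma 9. ∎

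*Proof of Corollary 4.* Theorem 3 gives both lower bounds. The upper bound for QMA(2; h) follows from the work of Kobayashi and Matsumoto [18], as noted in [8]. It can also be seen directly for both classes. A witness is specified by a Schmidt rank and two isometries of exponential size. A nondeterministic machine can guess these to sufficient precision and compute the acceptance probability.

For the second claim we use the monotonicity theorem of [8]: if $h_0\le h$ are polynomially bounded, then every QM(2; h₀) protocol can be converted into a protocol with $h$ EPR pairs and the same completeness and soundness. In particular,

$$\mathrm{QMA}(2)\subseteq\mathrm{QMA}(2;h)\subseteq\mathrm{NEXP},$$

which proves one direction.

For the other direction, suppose $h(n)\ge n^c$. Pad an NEXP-complete language polynomially, so that the verifier of Theorem 3 needs at most $n^c$ EPR pairs on padded inputs of length $n$. By monotonicity, the padded language is in QMA(2; h). It is still NEXP-complete, and QMA(2) is closed under polynomial-time reductions. Thus QMA(2; h) = QMA(2) implies QMA(2) = NEXP. ∎

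*Proof of Corollary 5.* By the PCP theorem [19], it is NP-hard to distinguish satisfiable 3CNF formulas from those in which every assignment violates a constant fraction of the clauses. Repeat clauses so that their number is a power of two, and apply the first part of Lemma 2.

Now $\delta$ is constant and $\log|\mathcal U|=O(\log n)$. Take a constant power of two $m\ge\max\{2,2/\varepsilon\}$. The registers then have polylogarithmically many qubits, so the verifier's measurement can be written down in quasipolynomial time.

On a yes-instance, the honest strategies have the maximum possible payoff 1, and so they form a Nash equilibrium. On a no-instance, Lemma 9 bounds every expected payoff by $\varepsilon$. ∎

## 5 Discussion of directions for further research

Several questions remain.

1. By Corollary 4, simulating polynomially many shared EPR pairs with unentangled proofs would show that QMA(2) = NEXP. The simulation in [8] loses a factor exponential in h in the gap. Can that loss be reduced?

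2. Our soundness error is inverse polynomial, because the witness grows polynomially with the number of sectors. Do polynomially many EPR pairs still capture NEXP when exponentially small error is required?

3. If the provers may also communicate classically, their witnesses are restricted only in Schmidt number [8]. The spectral norm bound in Lemma 6 then fails. Does that model capture NEXP with completeness 2/3 and soundness 1/3?

4. Can the reduction in Corollary 5 be made to run in polynomial time? Our argument compares entropies of order $\log N$ to within a constant, and this is why the number of coordinates grows with $\log N$.
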